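# Spaces of locally convex curves and affine Springer fibers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, for every $n$, the homotopy type of the spaces of locally convex curves in $\mathbb S^n$ with prescribed initial and final Frenet frames. The cases left open by earlier work are those of closed curves, in the sphere or in projective space, with $n\ge4$. We show that the space of such curves is homotopy equivalent to an explicit complex algebraic variety: the variety of self-dual lattices which are stable under a Jordan block. More generally, the space of closed locally convex curves in the flag manifold of any split real simple Lie group is homotopy equivalent to an affine Springer fiber. The proof fills each curve with a harmonic disc and then deforms the Higgs field of the disc. It follows that all components are simply connected, with torsion-free homology concentrated in even degrees. We compute the Betti numbers in types $A$, $D$, $E$ and $G$.

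## 1 Introduction

Fix $n\ge2$. A curve $\gamma:[0,1]\to\mathbb S^n$ is *locally convex*, or *nondegenerate*, if $\det(\gamma,\gamma',\dots,\gamma^{(n)})>0$. Orthonormalizing these vectors gives its Frenet frame, which we lift to $\operatorname{Spin}_{n+1}$. Let $\mathcal L_n(q)$ be the space of locally convex curves whose lifted frame goes from $1$ to $q$.

The main problem of Goulart and Saldanha in [GS1] is to find the homotopy type of these spaces. By [SS] and [GS2, Corollary 1.1], each of them is homotopy equivalent either to $\Omega\operatorname{Spin}_{n+1}$ or to some $\mathcal L_n(q)$ with $q$ central. The central case was solved for $n=2$ in [Sa] and for $n=3$ in [AGS]. We solve it for all $n$.

Let $V=\mathbb C((z))[\varepsilon]/(\varepsilon^{n+1})$, and let $\langle u,v\rangle$ be the coefficient of $\varepsilon^n$ in $uv$. A *lattice* is the $\mathbb C[[z]]$-span of a basis of $V$. Its dual is $\Lambda^\perp=\{v\mid\langle v,\Lambda\rangle\subseteq\mathbb C[[z]]\}$. Set
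$$\Theta_n=\{\Lambda\mid \varepsilon\Lambda\subseteq\Lambda,\ \text{and}\ \Lambda^\perp=\Lambda\ \text{or}\ \Lambda^\perp=z^{-1}\Lambda\}.$$
The last alternative occurs only for odd $n$. The set $\Theta_n$ is an increasing union of complex projective varieties, and we give it the direct limit topology.

**Theorem 1.** *For every $n\ge2$ there is a homotopy equivalence*
$$\bigsqcup_{q\in Z(\operatorname{Spin}_{n+1})}\mathcal L_n(q)\ \simeq\ \Theta_n .$$

The part of $\Theta_n$ corresponding to each $q$ is identified in the following more general statement.

Let $\mathfrak g=\mathfrak k\oplus\mathfrak p$ be a split real simple Lie algebra of rank $n$, with Cartan involution $\theta$ and Chevalley generators $E_j$ and $F_j=-\theta E_j$. Let $G$ be its connected adjoint group and $K$ the maximal compact subgroup. A curve $\Gamma$ in $K$ is *locally convex* if
$$\Gamma^{-1}\Gamma'=\sum_j\kappa_j\mathfrak a_j,\qquad \mathfrak a_j=F_j-E_j,\qquad \kappa_j>0 .$$
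Let $\mathcal L_G$ be the space of smooth locally convex loops $\Gamma:\mathbb R/2\pi\mathbb Z\to K$ with $\Gamma(0)=1$. Let $\mathcal L_G(q)$ consist of those in the class $q\in\pi_1(K)$.

For $\mathfrak g=\mathfrak{sl}_{n+1}(\mathbb R)$ we have $\pi_1(K)=Z(\operatorname{Spin}_{n+1})$ and $\mathcal L_G(q)\simeq\mathcal L_n(q)$. Indeed, the regularity required of the curves does not affect the homotopy type [GS1, Appendix B].

The *affine Grassmannian* $\operatorname{Gr}=K_{\mathbb C}((z))/K_{\mathbb C}[[z]]$ has one component for each element of $\pi_1(K)$. In Section 2 we fix a regular nilpotent element $e\in\mathfrak p_{\mathbb C}$ and a cocharacter $\rho$ of $K_{\mathbb C}$ with $[\rho,e]=e$. The *affine Springer fiber* of $e$ is
$$\operatorname{Gr}^e=\{g\in\operatorname{Gr}\mid \operatorname{Ad}_g^{-1}e\in\mathfrak p_{\mathbb C}[[z]]\}.$$
Let $\hat\eta\in\pi_1(K)$ be the class of the loop $z^\rho$. In type $A$ this is the endpoint of the convex curves, as in [GS1].

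**Theorem 2.** *There is a homotopy equivalence $\mathcal L_G\simeq\operatorname{Gr}^e$. It takes $\mathcal L_G(q)$ to the part of $\operatorname{Gr}^e$ lying in the component $\hat\eta q^{-1}$ of $\operatorname{Gr}$.*

This model can be used for computations. Let $\mathfrak k_j\subset\mathfrak k_{\mathbb C}$ and $\mathfrak p_j\subset\mathfrak p_{\mathbb C}$ be the eigenspaces of $\operatorname{ad}\rho$. Let $T\subset K_{\mathbb C}$ be the maximal torus centralizing $\rho$. Let $X^+$ be the set of cocharacters of $T$ with nonnegative weights on $\mathfrak p_1$, and set
$$d(\lambda)=\operatorname{tr}(\operatorname{ad}\lambda|\mathfrak p_{\ge2})-\operatorname{tr}(\operatorname{ad}\lambda|\mathfrak k_{\ge1}).$$

**Theorem 3.** *(a) Every component of $\mathcal L_G$ is simply connected. The integral homology of $\mathcal L_G$ is torsion-free and vanishes in odd degrees.*

*(b) Suppose $\mathfrak g$ has type $A_n$ with $n\ge2$, $D_n$, $E_n$ or $G_2$. Let $\widetilde K$ be the universal cover of $K$. Then the Poincaré series satisfy*
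$$P(\mathcal L_G(q))=P(\Omega\widetilde K)+\sum_{\lambda\in X^+,\ [z^{\lambda+\rho}]=q}t^{2d(\lambda)} .$$

The proof of Theorem 2 is a chain of weak homotopy equivalences
$$\mathcal L_G\ \simeq\ \mathcal F\ \supset\ \mathcal M\ \subset\ \mathcal B\ \simeq\ \mathcal H\ \supset\ \operatorname{Gr}^e. \tag{1}$$
Here $\mathcal F$, $\mathcal M$ and $\mathcal B$ consist of flat connections, harmonic connections and Higgs bundles on the disc, all asymptotic to one model at the boundary. The space $\mathcal H$ is a loop group description of $\mathcal B$.

The study of $\mathcal L_n(q)$ began with Little's count of components for $n=2$ [Li], extended to all $n$ by B. and M. Shapiro [ShSh]. Simple connectivity in type $A$ is proved in [GS2]. For general $G$, locally convex curves are the real opers of Drinfeld and Sokolov [DS], or the smooth positive curves of Fock and Goncharov [FG].

Our method does not use the itineraries of [GS1]. The middle of (1) is a version of the nonabelian Hodge correspondence [Hi1, Co, Si], whose boundary value form is due to Donaldson [Do]. The barrier argument is of the kind used by Li and Tam [LT]. The convex component is an analogue of Hitchin's component [Hi2], studied on noncompact surfaces by Li and Mochizuki [LM].

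Two other circles of ideas suggested the answer. One relates braid varieties and Stokes data to affine Springer fibers of regular semisimple elements [Tr, BBMY]. The other relates real groups to complex symmetric pairs [Ve, CN]. I have not found a comparison of spaces of locally convex curves with affine Springer fibers in the literature.

Section 2 fixes notation and collects the results we quote. Section 3 treats the two inclusions of $\mathcal M$. Section 4 compares $\mathcal F$ with $\mathcal L_G$, and Section 5 compares $\mathcal B$ with $\mathcal H$. Section 6 completes the proofs of Theorems 1 and 2. Theorem 3 is proved in Section 7, and Section 8 contains final remarks.

## 2 The principal triple and loop groups

We regard $G$ and $K_{\mathbb C}$ as groups of linear maps of $\mathfrak g_{\mathbb C}$. Fix a Hermitian inner product for which $K$ is unitary and $\operatorname{ad}X$ is self-adjoint for $X\in\mathfrak p\oplus i\mathfrak k$. Let $B\subset G$ be the connected Borel subgroup whose Lie algebra $\mathfrak b$ contains the $E_j$, so that $G=KB$.

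Choose $c_j>0$ such that
$$\xi=\sum c_jF_j,\qquad \xi^*=\sum c_jE_j,\qquad h=\tfrac12[\xi,\xi^*]$$
satisfy $[h,\xi]=\xi$. In type $A$, $\xi$ is the matrix $\mathfrak h_L$ of [GS1, Example 4.2]. The algebra $\mathfrak b$ is the sum of the eigenspaces of $\operatorname{ad}h$ with nonpositive eigenvalue. Set
$$\rho=\tfrac1{2i}(\xi-\xi^*),\qquad e=\tfrac14(\xi+\xi^*-2ih).$$
Then $[\rho,e]=e$, and $e,\rho,\bar e$ span a principal $\mathfrak{sl}_2$. Let $\mathfrak s$ be the centralizer of $\bar e$ in $\mathfrak g_{\mathbb C}$, and let $\mathcal S=e+\mathfrak s$.

**Fact 2.1** (Kostant [Ko]). *The space $\mathfrak s$ has a basis $f_1,\dots,f_n$ with $[\rho,f_j]=-m_jf_j$ and $1\le m_1\le\dots\le m_n=\mathsf h-1$, where $\mathsf h$ is the Coxeter number. For each $a\in\mathcal S$ we have $\mathfrak g_{\mathbb C}=[\mathfrak g_{\mathbb C},a]\oplus\mathfrak s$. There is an $\operatorname{Ad}$-invariant polynomial map $\chi:\mathfrak g_{\mathbb C}\to\mathcal S$ which is the identity on $\mathcal S$. The element $e+f_n$ is regular semisimple.*

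We shall use the identity
$$t^{-1}\operatorname{Ad}_{t^\rho}\Big(e+\sum a_jf_j\Big)=e+\sum t^{-m_j-1}a_jf_j. \tag{2}$$

**Lemma 2.2.** *We have $\mathcal S\subset\mathfrak p_{\mathbb C}$. For $a\in\mathcal S$, the map $\mathfrak k_{\mathbb C}\oplus\mathfrak s\to\mathfrak p_{\mathbb C}$, $(X,v)\mapsto[X,a]+v$, is bijective. Hence $(g,a)\mapsto\operatorname{Ad}_g^{-1}a$ is a local biholomorphism $K_{\mathbb C}\times\mathcal S\to\mathfrak p_{\mathbb C}$.*

*Proof.* Split $\mathfrak g_{\mathbb C}$ into $n$ irreducible $\theta$-stable modules for the principal $\mathfrak{sl}_2$. Each has odd dimension, and $\theta$ alternates on its weight spaces. It therefore contributes $+1$ or $-1$ to $\dim\mathfrak p-\dim\mathfrak k$, according to whether its lowest vector lies in $\mathfrak p_{\mathbb C}$ or in $\mathfrak k_{\mathbb C}$. Since $\mathfrak g$ is split, the total is $n$. Thus $\mathfrak s\subset\mathfrak p_{\mathbb C}$. The map is onto by Fact 2.1, and both sides have the same dimension. ∎

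Let $D$ be the open unit disc. Write $z=\exp(iw)$ with $w=x+iy$, so that $\partial D$ is given by $y=0$. Let $LK_{\mathbb C}$ be the group of smooth maps $\partial D\to K_{\mathbb C}$. It has three subgroups which we need:

- $L^+K_{\mathbb C}$, the loops extending holomorphically to $D$;
- $L_1^-K_{\mathbb C}$, those extending holomorphically to $1<|z|\le\infty$ with value $1$ at $\infty$;
- $\Omega K$, the loops in $K$ with value $1$ at $z=1$.

**Fact 2.3** ([PS, Chapter 8], [Do]). *(a) Multiplication $\Omega K\times L^+K_{\mathbb C}\to LK_{\mathbb C}$ is a homeomorphism. The same holds for the pair $U_N\subset GL_N(\mathbb C)$, also for loops of Sobolev class $H^1$. The points of $\operatorname{Gr}$ correspond to the Laurent polynomial loops in $\Omega K$.*

*(b) The sets $z^\lambda L_1^-K_{\mathbb C}$, for cocharacters $\lambda$ of $T$, give open charts covering $LK_{\mathbb C}/L^+K_{\mathbb C}$.*

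*(c) The map $\gamma\mapsto-(\bar\partial\gamma)\gamma^{-1}$ is a principal $L^+K_{\mathbb C}$-bundle from $C^\infty(\bar D,K_{\mathbb C})$ onto the space of smooth $\mathfrak k_{\mathbb C}$-valued $(0,1)$-forms on $\bar D$.*

We regard a loop $k\in\Omega K$ as a function of $x$ alone on the punctured disc.

**Lemma 2.4.** *Let $G'$ be $G$ or $K_{\mathbb C}$. Let $Q$ be $D$ or $\bar D$, and set $Q_t=Q\cap\{y\le t\}$. The two maps $\Omega K\times C^\infty(Q,G')\to C^\infty(Q_t,G')$ taking $(k,\gamma)$ to $\gamma k$ and to $k^{-1}\gamma$ are Serre fibrations and weak equivalences.*

*Proof.* Homotopies of smooth maps extend from $Q_t$ to $Q$, which gives the lifting property. The group $G'$ retracts to $K$, the set $Q$ is contractible, and $Q_t\simeq\mathbb S^1$. Up to homotopy, both maps are therefore homeomorphisms from $\Omega K\times K$ to the free loop space of $K$. ∎

For a family of spaces $X_t$ which increases as $t\downarrow0$, we write $X_*$ for its homotopy colimit. A family in $X_*$ with compact parameter space may be regarded as a family in some $X_t$.

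## 3 Harmonic connections on the disc

Give $D$ its hyperbolic metric and set $\delta=1-|z|^2$. Let $\mathcal E^r$ be the Banach space of functions, or forms, whose $C^{r,1/2}$-norm on the unit ball centered at $z$ is $o(\delta(z)^{1/2})$ as $|z|\to1$. The norm is the supremum of the ratio. Let $\mathcal E=\bigcap_r\mathcal E^r$.

Near $\partial D$, a $1$-form belongs to $\mathcal E$ if its coefficients in the frame $dx/y,\ dy/y$ are $o(y^{1/2})$, together with all their derivatives by $y\partial_x$ and $y\partial_y$.

For a $\mathfrak g$-valued $1$-form $\omega$, write $\omega=A+\Psi$ with $A$ in $\mathfrak k$ and $\Psi$ in $\mathfrak p$. Let $\alpha=A^{0,1}$ and $\Phi=\Psi^{1,0}$. The pair $(\alpha,\Phi)$ determines $\omega$. We say that $\omega$ is

- *flat* if $F_A+\frac12[\Psi\wedge\Psi]=0$ and $d_A\Psi=0$;
- *holomorphic* if $\bar\partial\Phi+[\alpha\wedge\Phi]=0$, that is, if $d_A\Psi=0$ and $d_A^*\Psi=0$;
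- *harmonic* if it is both flat and holomorphic.

Maps $\gamma:D\to G$ act on flat forms, and maps $\gamma:D\to K_{\mathbb C}$ act on holomorphic forms. The actions are
$$\omega\cdot\gamma=\operatorname{Ad}_\gamma^{-1}\omega+\gamma^{-1}d\gamma,\qquad (\alpha,\Phi)\cdot\gamma=(\operatorname{Ad}_\gamma^{-1}\alpha+\gamma^{-1}\bar\partial\gamma,\ \operatorname{Ad}_\gamma^{-1}\Phi).$$
They agree for maps into $K$.

Our model at the boundary is $\omega_0=(\xi\,dx+h\,dy)/y$. It is flat, being the Maurer–Cartan form of $\exp(x\xi)y^h$. Its components satisfy
$$\alpha_0=\frac{i\rho}{2y}\,d\bar w,\qquad \Phi_0=\frac ey\,dw,\qquad (\alpha_0,\Phi_0)\cdot y^{-\rho}=(0,\,e\,dw). \tag{3}$$
Hence $\omega_0$ is harmonic.

A *configuration* is a pair $(k,\omega)$, with $k\in\Omega K$ and $\omega$ smooth on $D$, such that $\omega\cdot k-\omega_0$ belongs to $\mathcal E$ on $\{y\le1\}$. We topologize configurations by $k\in C^\infty$, $\omega\in C^\infty_{\rm loc}$ and $\omega\cdot k-\omega_0\in\mathcal E$. Let $\mathcal F$, $\mathcal B$ and $\mathcal M=\mathcal F\cap\mathcal B$ be the spaces of flat, holomorphic and harmonic configurations.

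**Proposition 3.1.** *The space $\mathcal M$ is a deformation retract of both $\mathcal F$ and $\mathcal B$, by deformations which fix $k$.*

We treat both cases together. For $\mathcal F$, set $\mathfrak m=\mathfrak p$ and $\mu(\omega)=d_A^*\Psi$. For $\mathcal B$, set $\mathfrak m=i\mathfrak k$ and $\mu(\omega)=-i*(F_A+\frac12[\Psi\wedge\Psi])$.

In either case $\mu(\omega)$ is an $\mathfrak m$-valued function in $\mathcal E$, and it vanishes exactly when $\omega$ is harmonic. It is equivariant under maps into $K$. Differentiating the actions gives, for $s:D\to\mathfrak m$,
$$\frac d{d\tau}\Big|_{\tau=0}\mu(\omega\cdot\exp\tau s)=L_\omega s,\qquad L_\omega s=d_A^*d_As+\sum_j[\Psi_j,[\Psi_j,s]].$$
Here $\Psi_j$ are the components of $\Psi$ in an orthonormal frame. With $\Delta=-d^*d$, we have
$$\tfrac12\Delta|s|^2=|d_As|^2+|[\Psi,s]|^2-\langle L_\omega s,s\rangle. \tag{4}$$

**Lemma 3.2.** *Suppose $\omega$ is uniformly bounded in $C^{r+1,1/2}$. Then $L_\omega:\mathcal E^{r+2}\to\mathcal E^r$ is an isomorphism, with inverse bounded in terms of that bound. Moreover $\sup\delta^{-1/2}|s|\le4\sup\delta^{-1/2}|L_\omega s|$.*

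*Proof.* Equation (4) and Kato's inequality give $\Delta|s|\ge-|L_\omega s|$ in the weak sense. A direct computation gives $\Delta\delta^\beta\le-\beta(1-\beta)\delta^\beta$ for $0<\beta<1$. The maximum principle now yields the last estimate, for any $s$ vanishing on the boundary of a smaller disc or at infinity.

Solve the Dirichlet problem on an exhaustion of $D$ and pass to the limit by Schauder estimates. If the right side has compact support, the barrier $\delta^{3/4}$ shows that the solution is in $\mathcal E^{r+2}$. Such right sides are dense in $\mathcal E^r$. ∎

*Proof of Proposition 3.1.* Given $\omega$, we look for gauge transformations $\gamma_t$, $0\le t\le1$, with $\gamma_t-1\in\mathcal E$ and
$$\gamma_0=1,\qquad \gamma_t^{-1}\dot\gamma_t=s_t,\qquad L_{\omega\cdot\gamma_t}s_t=-\mu(\omega).$$
By Lemma 3.2, for each $r\ge2$ this is an ordinary differential equation for $\gamma_t-1\in\mathcal E^r$. Its right side is smooth and bounded on bounded sets. Along a solution, $\mu(\omega\cdot\gamma_t)=(1-t)\mu(\omega)$. To reach $t=1$ it suffices to bound $\gamma_t-1$ in every $\mathcal E^r$.

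Lemma 3.2 gives $|s_t|\le C\delta^{1/2}$, and hence $|\gamma_t-1|\le C\delta^{1/2}$. Write $\gamma_t=\exp(u)\kappa$ with $u$ in $\mathfrak m$ and $\kappa$ in $K$. Then
$$\mu(\omega\cdot\exp u)=(1-t)\operatorname{Ad}_\kappa\mu(\omega). \tag{5}$$
The left side is $-J(u)\Delta u$ plus terms at most quadratic in $du$, where $J(u)=\sinh(\operatorname{ad}u)/\operatorname{ad}u$ is invertible. Thus $|\Delta u|\le C(1+|du|^2)$.

Next apply (4) to $s=u$ and the forms $\omega\cdot\exp\tau u$, and integrate over $0\le\tau\le1$. The last term integrates to $\langle\mu(\omega\cdot\exp u)-\mu(\omega),u\rangle$, which is bounded. Since $u$ is bounded, the first two terms are at least $c|du|^2-C$. We obtain
$$\Delta|u|^2\ge c|du|^2-C,\qquad c>0 .$$

These two inequalities bound $du$ uniformly in $t$. Otherwise, rescale around points where $|du|$ is maximal. A subsequence converges in $C^1_{\rm loc}$ to a bounded nonconstant map $u_\infty$ on $\mathbb C$ with $\Delta|u_\infty|^2\ge c|du_\infty|^2$. This is impossible, because bounded subharmonic functions on $\mathbb C$ are constant.

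Now (5) gives $|\Delta u|\le C(|u|+|du|+\delta^{1/2})$. Hence the $W^{2,p}$-norms of $u$ on unit balls are $O(\delta^{1/2})$ for all finite $p$. The function $\tilde s=\operatorname{Ad}_\kappa s_t$ and the map $\kappa$ satisfy
$$L_{\omega\cdot\exp u}\tilde s=-\operatorname{Ad}_\kappa\mu(\omega),\qquad \dot\kappa\kappa^{-1}=\tanh(\tfrac12\operatorname{ad}u)\,\tilde s .$$
The first equation gives the same bound for $\tilde s$. The second, integrated in $t$, gives it for $\kappa-1$. Feeding this back into (5) and repeating, with Schauder estimates, bounds all the norms.

The path $\omega\cdot\gamma_t$ ends in $\mathcal M$ and is constant when $\mu(\omega)=0$. For fixed $k$ it depends continuously on $\omega$. Nearby loops $k$ differ by maps into $K$ which are smooth on $\bar D$, and the construction is equivariant under these. It is therefore continuous in $(k,\omega)$. ∎

## 4 Flat connections and curves

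Let $\mathcal O$ be the space of smooth loops $c:\mathbb R/2\pi\mathbb Z\to G$ with $c(0)=1$ and $c^{-1}c'\in\xi+\mathfrak b$.

**Lemma 4.1.** *There is a homotopy equivalence $\mathcal O\simeq\mathcal L_G$ preserving classes in $\pi_1(G)=\pi_1(K)$.*

*Proof.* Write a loop in $G$ as $c=\Gamma\nu$, with $\Gamma$ in $K$ and $\nu$ in $B$. Modulo $\mathfrak b$ we have
$$c^{-1}c'\equiv\operatorname{Ad}_\nu^{-1}(\Gamma^{-1}\Gamma'),\qquad \operatorname{Ad}_\nu\xi\equiv\sum\kappa_j\mathfrak a_j,$$
where the $\kappa_j>0$ are coordinates of $\nu$ in $B/[B,B]$. Since $\mathfrak k\to\mathfrak g/\mathfrak b$ is bijective, $c^{-1}c'\in\xi+\mathfrak b$ if and only if $\Gamma^{-1}\Gamma'=\sum\kappa_j\mathfrak a_j$.

The space of such loops with $c(0)\in B$ is therefore homeomorphic both to $B\times\mathcal O$ and to $\mathcal L_G\times C^\infty(\mathbb S^1,[B,B])$. The extra factors are contractible. ∎

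The next lemma corrects a long loop which almost satisfies the condition.

**Lemma 4.2.** *There is $\epsilon_0>0$ with the following property. Let $\ell\ge2$, and let $c:\mathbb R/\ell\mathbb Z\to G$ satisfy $c^{-1}c'=\xi+\epsilon$ with $|\epsilon|\le\epsilon_0$. Then there is a loop $\tilde c=c\exp\sigma$ with $\tilde c^{-1}\tilde c'\in\xi+\mathfrak b$. Whenever $\|\epsilon\|_{C^r}\le1$ we have $\|\sigma\|_{C^{r+1}}\le C_r\|\epsilon\|_{C^r}$, with $C_r$ independent of $\ell$. The function $\sigma$ depends continuously on $(\ell,\epsilon)$ and vanishes if $\epsilon$ takes values in $\mathfrak b$.*

*Proof.* The spaces $(\operatorname{ad}\xi)^j\mathfrak b$ span $\mathfrak g$. We can therefore choose functions $b_i\in C_c^\infty((0,\frac12),\mathfrak b)$ such that the integrals $\int\operatorname{Ad}_{\exp(s\xi)}b_i(s)\,ds$ form a basis of $\mathfrak g$.

Let $\epsilon_+$ be the component of $\epsilon$ orthogonal to $\mathfrak b$, and let $0\le\tau\le1$. Consider an interval of length between $\frac12$ and $2$, translated to start at $0$. By the implicit function theorem there are unique small numbers $v_i=O(\sup|\epsilon_+|)$ such that
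$$\xi+\epsilon-\tau\epsilon_++\sum v_ib_i$$
has the same holonomy over this interval as $\xi+\epsilon$.

Divide the circle into $N$ equal intervals and make this replacement on each. We obtain a smooth loop $R_N^\tau c$ which agrees with $c$ at the division points. It satisfies the required estimates, by continuous dependence for differential equations on intervals of bounded length.

For $N\le\ell\le N+1$, set $\tilde c=R^1_{N+1}R_N^{N+1-\ell}c$. At an integer $\ell=N$, both definitions give $R^1_Nc$. ∎

**Proposition 4.3.** *The spaces $\mathcal F$ and $\mathcal L_G$ are weakly equivalent. Configurations with $[k]=q$ correspond to $\mathcal L_G(q)$.*

*Proof.* For $(k,\omega)\in\mathcal F$, write $\omega=\gamma^{-1}d\gamma$ with $\gamma:D\to G$, unique up to left translation. Set $g=\gamma k$ on $\{y\le1\}$, so that $g^{-1}dg-\omega_0\in\mathcal E$.

Let $\mathcal F_t\subset\mathcal F$ consist of the configurations for which, up to left translation,
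$$g(x,y)=c(x)\,y^h\quad\text{for } y\le t,\qquad c\in\mathcal O .$$
Every such $g$ satisfies the asymptotic condition. Indeed, $\operatorname{Ad}_{y^{-h}}$ is bounded on $\mathfrak b$ for $y\le1$, so $g^{-1}dg-\omega_0$ has hyperbolic norm $O(y)$. By Lemma 2.4, the map $\mathcal F_t\to\mathcal O$ is a weak equivalence, and $[c]=[k]$. It remains to prove that $\mathcal F_*\to\mathcal F$ is a weak equivalence.

Consider a compact family in $\mathcal F$. All estimates below are uniform in the family and include derivatives by $y\partial_x$ and $y\partial_y$.

For small $t$, the loop $g(\cdot,t)$ with parameter $x/t$ has logarithmic derivative $\xi+o(t^{1/2})$. Let $\tilde c_t(x)$ be its correction by Lemma 4.2. Integrating along vertical segments, we find that for $t\le y\le2t$,
$$g(x,y)=\tilde c_t(x)\,(y/t)^h\exp\sigma_t(x,y),\qquad \sigma_t=o(t^{1/2}).$$
Fix a smooth function $\psi$ equal to $0$ near $(-\infty,1]$ and to $1$ near $[2,\infty)$. Define $g_t=g$ for $y\ge2t$, and
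$$g_t=\tilde c_t(x)\,(y/t)^h\exp\big(\psi(y/t)\,\sigma_t\big)\qquad\text{for } y\le2t .$$
Together with the unchanged loop $k$, this defines a configuration in $\mathcal F_t$.

On $\{y\le2t\}$, the form $g_t^{-1}dg_t-\omega_0$ has hyperbolic norm at most $o(t^{1/2})\,y/t$. Its norm in each $\mathcal E^r$ on that region therefore tends to zero with $t$. The same is true of $g^{-1}dg-\omega_0$. Hence the new configurations converge to the original ones as $t\to0$.

We have deformed the family into $\mathcal F_t$. Members of $\mathcal F_{2t}$ do not move. This proves that all relative homotopy groups vanish. ∎

## 5 Higgs fields

Let $\widetilde{\mathcal H}$ be the space of pairs $(g,\varphi)$ such that $g\in LK_{\mathbb C}$, the map $\varphi:\bar D\to\mathfrak p_{\mathbb C}$ is smooth and holomorphic, and
$$a:=\operatorname{Ad}_g\varphi\ \text{ takes values in }\mathcal S\text{ on }\partial D .$$
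Then $a=\chi(\varphi)$ extends holomorphically to $D$. The group $L^+K_{\mathbb C}$ acts by $(g,\varphi)\cdot\gamma=(g\gamma,\operatorname{Ad}_\gamma^{-1}\varphi)$, preserving $a$. Let $\mathcal H$ be the quotient.

By Fact 2.3(a), we may regard $\mathcal H$ as the space of pairs $(g,a)$, with $g\in\Omega K$ and $a:\bar D\to\mathcal S$ smooth and holomorphic, such that $\operatorname{Ad}_g^{-1}a$ extends holomorphically to $D$. In particular, $g\mapsto(g,e)$ is a continuous injection $\operatorname{Gr}^e\to\mathcal H$.

**Remark 5.1.** By Lemma 2.2, a uniformly small deformation of $\varphi$ lifts uniquely to a small deformation of $(g,\varphi)$ in $\widetilde{\mathcal H}$. For the same reason, $g$ extends uniquely to a thin annulus $0\le y\le t$ so that $\operatorname{Ad}_g\varphi\in\mathcal S$ there. Both statements hold uniformly on compact families.

**Proposition 5.2.** *The spaces $\mathcal B$ and $\mathcal H$ are weakly equivalent. The classes in $\pi_1(K)$ are related by $[g]=\hat\eta\,[k]^{-1}$.*

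*Proof. Step 1: normal form near the boundary.* Let $\mathcal B_t\subset\mathcal B$ be defined by requiring $\operatorname{Ad}_k^{-1}\Phi\in\mathcal S\,dw/y$ for $y\le t$.

For any holomorphic configuration, $\operatorname{Ad}_k^{-1}\Phi=(e+\epsilon)\,dw/y$ with $\epsilon\in\mathcal E$. For a compact family and small $t$, Lemma 2.2 gives a unique small $\mathfrak k_{\mathbb C}$-valued function $\sigma$ on $\{y\le2t\}$ with $\operatorname{Ad}_{\exp(-\sigma)}(e+\epsilon)\in\mathcal S$. It belongs to $\mathcal E$.

With $\psi$ as in Section 4, act by $\exp\big(\tau(1-\psi(y/t))\operatorname{Ad}_k\sigma\big)$ for $0\le\tau\le1$. This deforms the family into $\mathcal B_t$ and fixes the members of $\mathcal B_{2t}$. Thus $\mathcal B_*\to\mathcal B$ is a weak equivalence.

*Step 2: a holomorphic frame.* Act on $\mathcal B_t$, $t\le\frac12$, by the gauge transformation $k\,y^{-(1-\psi(2y))\rho}k^{-1}$. By (2), for $y\le t$ we now have
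$$(\alpha,\Phi)\cdot k=(\alpha',\,a\,dw),\qquad a=e+\sum a_jf_j .$$
Holomorphicity says that $\bar\partial a+[\alpha',a]=0$. By Lemma 2.2 this forces $\alpha'=0$ and $\bar\partial a=0$. By (2) and (3), the asymptotic condition then says exactly that $y^{m_j+1}a_j\in\mathcal E$ for all $j$.

We identify $\mathcal B_t$ with the space of holomorphic triples $(k,\alpha,\Phi)$ having these properties.

*Step 3: the closed disc.* Let $\bar{\mathcal B}_t$ be the space of such triples which are smooth on $\bar D$, with the topology of $C^\infty(\bar D)$. It maps continuously into $\mathcal B_t$.

Pull $(\alpha,\Phi)$ back by $z\mapsto\exp(-\tau)z$, that is, by $y\mapsto y+\tau$, for $0\le\tau\le t/2$. This is a homotopy of maps $\mathcal B_t\to\mathcal B_{t/2}$ which ends in $\bar{\mathcal B}_{t/2}$. It is continuous at $\tau=0$, because
$$\sup\, y^{m_j+1/2}\,|a_j(x,y+\tau)-a_j(x,y)|\to0 .$$
For small $y$ this follows from the condition $y^{m_j+1}a_j\in\mathcal E$, and elsewhere from uniform continuity. Derivatives are controlled by Cauchy's estimates. The same formula gives a homotopy on $\bar{\mathcal B}_t$. Hence $\bar{\mathcal B}_*\to\mathcal B_*$ is a weak equivalence.

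*Step 4: trivialization.* Let $\widehat{\mathcal B}_t$ be the space of triples $(k,\gamma,\varphi)$, with $\gamma\in C^\infty(\bar D,K_{\mathbb C})$ and $\varphi$ holomorphic, such that $(0,\varphi\,dz)\cdot\gamma^{-1}$ and $k$ define a point of $\bar{\mathcal B}_t$. By Fact 2.3(c), it is a principal $L^+K_{\mathbb C}$-bundle over $\bar{\mathcal B}_t$.

Since $dz=iz\,dw$, equation (2) shows that the defining condition is
$$\operatorname{Ad}_g\varphi\in\mathcal S\ \text{ for } y\le t,\qquad\text{where } g=(iz)^\rho k^{-1}\gamma .$$
Let $\widetilde{\mathcal H}_t$ be the space of pairs $(g,\varphi)$ satisfying this condition, with $g$ smooth on $\{0\le y\le t\}$. The map $\widehat{\mathcal B}_t\to\widetilde{\mathcal H}_t$ is a pullback of the fibration in Lemma 2.4, so it is a weak equivalence. By Remark 5.1, so is $\widetilde{\mathcal H}_*\to\widetilde{\mathcal H}$.

The composite is equivariant for $L^+K_{\mathbb C}$. It therefore induces a weak equivalence $\bar{\mathcal B}_*\to\mathcal H$ of the bases. The formula for $g$ gives the relation between the classes. ∎

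## 6 The affine Springer fiber

**Proposition 6.1.** *The map $\operatorname{Gr}^e\to\mathcal H$ is a weak equivalence.*

The proof combines the flow of [PS, Section 8.9] with the scaling (2).

*Proof.* Consider a family in $\mathcal H$ parametrized by a closed ball, whose restriction to the boundary is a family in $\operatorname{Gr}^e$. We deform it into $\operatorname{Gr}^e$, keeping the boundary in $\operatorname{Gr}^e$.

*Step 1: polynomial data.* Move $\varphi$ along a segment to its Taylor polynomial of large degree, and lift by Remark 5.1. On the boundary, $\varphi=\operatorname{Ad}_g^{-1}e$ is already a polynomial of bounded degree, so nothing moves there. We may now assume that $a=\chi(\varphi)=e+\sum a_j(z)f_j$, where the $a_j$ are polynomials of degree less than a fixed $N$.

*Step 2: the flow.* By Fact 2.3(b), each coset in $LK_{\mathbb C}/L^+K_{\mathbb C}$ has a representative $g$ which extends holomorphically to $1<|z|<\infty$. Two such representatives differ by an entire map. For $0<t\le1$ we may therefore define
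$$g_t(z)=t^{-N\rho}g(z/t),\qquad a_t(z)=e+\sum t^{N(m_j+1)}a_j(z/t)f_j .$$
The charts of Fact 2.3(b) show that this is continuous in $(g,t)$.

The function $\varphi=\operatorname{Ad}_g^{-1}a$ is entire, and (2) gives $\operatorname{Ad}_{g_t}^{-1}a_t=t^N\varphi(z/t)$. Thus we have a deformation in $\mathcal H$. It preserves $\operatorname{Gr}^e$, and $a_t\to e$ as $t\to0$.

*Step 3: compactness.* Let $\mathbf H$ be the Hilbert space of loops in $\mathfrak g_{\mathbb C}$ of Sobolev class $H^1$. Write $\mathbf H=\mathbf H_+\oplus\mathbf H_-$, according to nonnegative and negative powers of $z$. Set $W=\operatorname{Ad}_g\mathbf H_+$ and $W_t=\operatorname{Ad}_{g_t}\mathbf H_+$.

If $[\rho,v]=lv$, give $z^jv$ the weight $j+Nl$. Let $\mathbf H_{\ge d}$ and $\mathbf H_{<d}$ be the corresponding closed spans. Let $R_t$ multiply vectors of weight $m$ by $t^{-m}$.

The elements of $W$ with finitely many positive Fourier modes are the $\operatorname{Ad}_gp$ with $p$ a polynomial. Since $R_t\operatorname{Ad}_gp=\operatorname{Ad}_{g_t}p(z/t)$, their images under $R_t$ are dense in $W_t$.

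Our family is covered by finitely many charts. Hence for large $d$ all its members satisfy $W\cap\mathbf H_{<-d}=0$ and $W+\mathbf H_{<d}=\mathbf H$. It follows that $W$ is the direct sum of the graphs of two operators
$$S:\mathbf H_{\ge d}\to\mathbf H_{<d},\qquad S':W^0\to\mathbf H_{<-d},$$
where $W^0$ is a subspace of the finite-dimensional space $\mathbf H_{\ge-d}\cap\mathbf H_{<d}$. The second graph is $W\cap\mathbf H_{<d}$. By compactness, we may take $S$ and $S'$ uniformly bounded.

Then $W_t$ is the sum of the graphs of $R_tSR_t^{-1}$ and $R_tS'R_t^{-1}$. Both have norm $O(t)$, since $S$ and $S'$ strictly lower weights. Thus $W_t$ is at distance $O(t)$, in the operator norm of orthogonal projections, from $\mathbf H_{\ge d}\oplus R_tW^0$. The latter subspaces lie in a compact Grassmannian.

Let $Z\subset\operatorname{Gr}^e$ be the projective variety defined by $\mathbf H_{\ge d}\subseteq W\subseteq\mathbf H_{\ge-d}$. It is invariant under the flow. Enlarging $d$, we assume that it contains the boundary family.

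We claim that the representatives of the $g_t$ in $\Omega K$ approach $Z$ uniformly as $t\to0$. Take any members of the family and any times $t_i\to0$. After passing to a subsequence, the resulting subspaces $W_i$ converge to some $W_\infty$ lying between $\mathbf H_{\ge d}$ and $\mathbf H_{\ge-d}$.

The limit is stable under multiplication by $z$. Hence $W_\infty=p\mathbf H_+$ for a Laurent polynomial loop $p$ in $GL(\mathfrak g_{\mathbb C})$. For large $i$, the space $p^{-1}W_i$ is the graph of an operator $S_i:\mathbf H_+\to\mathbf H_-$, and $S_i\to0$. Therefore $W_i=p\,b_i\mathbf H_+$, where the loop $b_i$ is given by $b_iv=v+S_iv$ for $v\in\mathfrak g_{\mathbb C}$ and tends to $1$ in $H^1$.

By Fact 2.3(a), the unitary representatives of the $W_i$ converge uniformly to the Laurent polynomial unitary representative of $W_\infty$. This loop takes values in $K$, since $K$ is closed. Finally, $a_{t_i}\in W_i$ and $a_{t_i}\to e$, so $e\in W_\infty$. The limit thus belongs to $Z$, proving the claim.

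*Step 4: retraction.* The variety $Z$ is a compact polyhedron. There is therefore a retraction $r$ onto $Z$ of a neighborhood of $Z$ in the space of continuous loops.

Replace the family by its image at a small time $t$. Then $\varphi=\operatorname{Ad}_g^{-1}a$ is uniformly close to the holomorphic map $\operatorname{Ad}_{r(g)}^{-1}e$. Join the two by a segment and lift it by Remark 5.1. By local uniqueness the lift ends at $(r(g),e)$. It is constant for the members of the boundary family. ∎

*Proof of Theorem 2.* Propositions 4.3, 3.1, 5.2 and 6.1 give the chain (1) and the correspondence of classes. The space $\mathcal L_G$ is a metrizable manifold, and $\operatorname{Gr}^e$ is a direct limit of compact polyhedra. Both have the homotopy type of CW complexes, so they are homotopy equivalent. ∎

*Proof of Theorem 1.* For $\mathfrak g=\mathfrak{sl}_{n+1}(\mathbb R)$, the element $e$ is a symmetric nilpotent matrix with a single Jordan block. A cyclic vector identifies $\mathbb C^{n+1}$ with $\mathbb C[\varepsilon]/(\varepsilon^{n+1})$, and $e$ with multiplication by $\varepsilon$.

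The bilinear form becomes the coefficient of $\varepsilon^n$ in $cuv$, for some unit $c$. Dividing the cyclic vector by a square root of $c$, we get $c=1$.

The group $K_{\mathbb C}$ is $SO_{n+1}(\mathbb C)$ modulo its center. Its affine Grassmannian consists of the lattices with $\Lambda^\perp=\Lambda$ or $\Lambda^\perp=z^{-1}\Lambda$. The condition defining $\operatorname{Gr}^e$ is $\varepsilon\Lambda\subseteq\Lambda$. ∎

## 7 Cells and homology

By Lemma 2.2, $\operatorname{ad}e:\mathfrak k_j\to\mathfrak p_{j+1}$ is bijective for $j\ge0$. The stabilizer of $e$ in $T$ is trivial, since $e$ is regular and $G$ is adjoint. Hence the weights $\beta_1,\dots,\beta_r$ of $T$ on $\mathfrak p_1$ form a basis of the character lattice, and $e=\sum e_i$ with $e_i\ne0$ of weight $\beta_i$.

Let $\omega_1,\dots,\omega_r$ be the dual basis, so that $X^+=\bigoplus\mathbb N\omega_i$ and $\rho=\sum\omega_i$. The weights of $T$ on the positive eigenspaces of $\operatorname{ad}\rho$ are sums of the $\beta_i$. Thus the Killing form satisfies $(\rho,\lambda)>0$ for nonzero $\lambda\in X^+$.

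The action of $t^\rho$ preserves $\operatorname{Gr}^e$. Its fixed points there are the $z^{-\lambda}$ with $\lambda\in X^+$. Let $C_\lambda\subset\operatorname{Gr}^e$ be the set attracted to $z^{-\lambda}$ as $t\to0$.

**Lemma 7.1.** *The set $C_\lambda$ is an affine space of dimension $d(\lambda)$. For each $m$, the union $Y_m$ of the $C_\lambda$ with $(\rho,\lambda)\ge m$ is closed.*

*Proof.* Let $U$ be the unipotent group with Lie algebra $\mathfrak k_{\ge1}$, and set $e_\lambda=\sum z^{\beta_i(\lambda)}e_i$. Then $C_\lambda$ consists of the points $z^{-\lambda}u$, with $u\in U((z))/U[[z]]$, such that $\operatorname{Ad}_u^{-1}e_\lambda\in\mathfrak p_{\mathbb C}[[z]]$.

Solve this condition one weight at a time. At step $j$ we must solve an inhomogeneous linear equation for the map
$$\operatorname{ad}e_\lambda:\ \mathfrak k_j((z))/\mathfrak k_j[[z]]\to\mathfrak p_{j+1}((z))/\mathfrak p_{j+1}[[z]].$$
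This map is onto. The dimension of its kernel is the valuation of the determinant, namely $\operatorname{tr}(\operatorname{ad}\lambda|\mathfrak p_{j+1})-\operatorname{tr}(\operatorname{ad}\lambda|\mathfrak k_j)$. Summing over $j\ge1$ gives $d(\lambda)$.

The closure of $U((z))z^{-\lambda}$ is the union of the orbits $U((z))z^{-\lambda'}$ for which $\lambda'-\lambda$ is a sum of positive coroots of $K_{\mathbb C}$ [MV, Proposition 3.1]. This proves the second claim. ∎

Closures of cells thus run towards larger $\lambda$, so this is not a CW structure. To control homology we approximate $e$. The next proof is the argument of Goresky, Kottwitz and MacPherson [GKM].

**Lemma 7.2.** *Let $N>0$ be prime to $\mathsf h$ and set $a_N=e+z^Nf_n$. Define $\operatorname{Gr}^{a_N}$ in the same way as $\operatorname{Gr}^e$. Then $\operatorname{Gr}^{a_N}$ is a projective variety paved by affine spaces.*

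*Proof.* If $[\rho,v]=lv$, give $z^jv$ the degree $j\mathsf h+Nl$. Then $a_N$ is homogeneous of degree $N$, so the corresponding $\mathbb C^*$-action preserves $\operatorname{Gr}^{a_N}$. The degree zero part of $\mathfrak k_{\mathbb C}((z))$ is $\mathfrak k_0$. Hence the attracting sets in $\operatorname{Gr}$ are the orbits of an Iwahori subgroup, and these pave $\operatorname{Gr}$ by affine spaces.

The orbit of $z^{-\lambda}$ meets $\operatorname{Gr}^{a_N}$ exactly when $a_N$ lies in $\Lambda=\operatorname{Ad}_{z^{-\lambda}}\mathfrak p_{\mathbb C}[[z]]$. This happens for finitely many $\lambda$. It suffices to show that each intersection is smooth at $z^{-\lambda}$, since the contracting action then makes it an affine space.

The intersection is defined by an equation whose differential is
$$\operatorname{ad}a_N:\ \mathfrak k_{\mathbb C}((z))_{>0}\to\mathfrak p_{\mathbb C}((z))_{>N}\big/\Lambda_{>N},$$
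where subscripts refer to the degree. Suppose this is not onto. By duality there is a nonzero homogeneous $v\in z\Lambda$, of negative degree, which commutes with $a_N$.

Since $a_N$ is regular semisimple, $v$ is semisimple. A homogeneous invariant polynomial of positive degree takes on $v$ a value which is both a multiple of a negative power of $z$ and an element of $z\mathbb C[[z]]$. All these values vanish, so $v$ is nilpotent. This is a contradiction. ∎

*Proof of Theorem 3(a).* A compact set $Z\subset\operatorname{Gr}^e$ is contained in $\operatorname{Gr}^{a_N}$ for large $N$. The map $Z\to\mathcal H$ is homotopic, through the maps $g\mapsto(g,\,e+sz^Nf_n)$, to the composite $Z\subset\operatorname{Gr}^{a_N}\to\mathcal H$.

By Proposition 6.1 and Lemma 7.2, the inclusion $Z\subset\operatorname{Gr}^e$ therefore factors up to homotopy through a finite complex with only even cells. This kills loops and odd homology classes. A torsion class is already torsion in some compact $Z$, so it is killed too. ∎

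For part (b) we quote a classification. Call an $\mathfrak{sl}_2$-triple $(e',h',f')$ with $e',f'\in\mathfrak p_{\mathbb C}$ and $h'\in\mathfrak k_{\mathbb C}$ *magical* if its centralizer lies in $\mathfrak k_{\mathbb C}$ and all highest weight vectors of positive weight lie in $\mathfrak p_{\mathbb C}$.

**Fact 7.3** ([BCGGO]). *For a split real form of type $A$, $D$, $E$ or $G$, every magical triple is principal.*

**Lemma 7.4.** *Suppose $\mathfrak g$ is as in Theorem 3(b). Let $I$ be a proper nonempty subset of $\{1,\dots,r\}$, and let $X_I=\bigoplus_{i\in I}\mathbb N\omega_i$. There are $\lambda\in X_I$ and $\lambda'\in X^+\smallsetminus X_I$ such that $z^{-\lambda}$ and $z^{-\lambda'}$ lie in the same component of $\operatorname{Gr}^e$.*

*Proof.* Complete the nonzero, nonregular nilpotent $e'=\sum_{i\notin I}e_i$ to a triple with $h'\in\mathfrak k_0$ and $f'\in\mathfrak p_{-1}$.

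We claim that $\mathfrak k_{\mathbb C}$ contains a highest weight vector of positive weight. Suppose not. An element of $\mathfrak p_{\mathbb C}$ centralizing the triple maps such vectors to such vectors in $\mathfrak k_{\mathbb C}$, so it kills them. It then centralizes all the nontrivial summands of $\mathfrak g_{\mathbb C}$. These generate an ideal, so the element is zero. The triple is thus magical, contrary to Fact 7.3.

Choose such a vector $v\in\mathfrak k_{\mathbb C}$ which is also an eigenvector of $\operatorname{ad}\rho$. Complete it to a triple $(v,h_v,v^-)$ in $\mathfrak k_{\mathbb C}$ with $h_v\in\mathfrak k_0$. Since $[v,e']=0$, the curve $s\mapsto z^{-\lambda}\exp(sv/z)$ lies in $\operatorname{Gr}^e$ whenever $\lambda\in X_I$ has sufficiently large coordinates.

A computation in $SL_2$ shows that this curve tends to $z^{-\lambda-h_v}$ as $s\to\infty$. Now $h'$ is orthogonal to $X_I$, while $(h',h_v)=([h',v],v^-)\ne0$. Take $\lambda'=\lambda+h_v$. ∎

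*Proof of Theorem 3(b).* We use rational coefficients and write $H_j=H_j(\operatorname{Gr}^e)$.

*Step 1: a filtration.* Let $\mathsf H_j$ be the direct limit of the equivariant Borel–Moore homology groups, for the action of $t^\rho$, of the invariant projective subvarieties of $\operatorname{Gr}^e$. These form a module over $\mathbb Q[u]$, with $\deg u=-2$. There is a Gysin sequence
$$H_{j+1}\to\mathsf H_{j+2}\xrightarrow{\ u\ }\mathsf H_j\to H_j .$$
The localization theorem [EG] identifies $\mathsf H_*[u^{-1}]$ with $R[u^{\pm1}]$, where $R=\mathbb Q[X^+]=\mathbb Q[x_1,\dots,x_r]$. Here $x^\lambda$ is the class of the point $z^{-\lambda}$.

The map $\mathsf H_{2j}\to H_{2j}$ is onto. Indeed, by the proof of (a), $H_{2j}$ is spanned by the images of algebraic cycles in the varieties $\operatorname{Gr}^{a_N}$. Replacing $z$ by $sz$ and letting $s\to0$ specializes such a cycle to a cycle in $\operatorname{Gr}^e$, homologous to it in $\mathcal H$. Its limit under $t^\rho$ is an invariant cycle, which has an equivariant class.

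By (a), $u$ is injective in even degrees. We obtain subspaces $J_j=u^j\mathsf H_{2j}$ of $R$ with
$$R=J_0\supseteq J_1\supseteq\cdots,\qquad H_{2j}=J_j/J_{j+1}.$$

*Step 2: products.* Consider the Beilinson–Drinfeld Grassmannian of modifications of the trivial bundle at the two points $0$ and $s$ [MV, Section 5]. The condition that $e$ have no poles defines a closed invariant subfamily. Its fiber is $\operatorname{Gr}^e\times\operatorname{Gr}^e$ for $s\ne0$ and $\operatorname{Gr}^e$ for $s=0$.

Specialization to $s=0$ gives maps $\mathsf H_{2j}\otimes\mathsf H_{2l}\to\mathsf H_{2j+2l}$. On fixed points it takes $z^{-\lambda}(z-s)^{-\lambda'}$ to $z^{-\lambda-\lambda'}$. Hence $J_jJ_l\subseteq J_{j+l}$. In particular the $J_j$ are ideals, and $J_1^j\subseteq J_j$.

*Step 3: splitting.* Translation by $z^{-\rho}$ maps $\operatorname{Gr}^e$ into itself and acts on $R$ as multiplication by $x^\rho=x_1\cdots x_r$. The direct limit of $\operatorname{Gr}^e$ under this map is $\bigcup_m\operatorname{Gr}^{z^me}=\operatorname{Gr}$, which is homotopy equivalent to $\Omega K$ [PS]. Therefore
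$$(J_j/J_{j+1})[x^{-\rho}]=H_{2j}(\Omega K). \tag{6}$$

Since $\pi_1(K)$ is finite, $J_1$ has finitely many zeros with all coordinates nonzero. It has no zero whose nonzero coordinates form a proper nonempty set $I$. Indeed, at such a point the element $x^\lambda-x^{\lambda'}\in J_1$ given by Lemma 7.4 does not vanish.

Thus each $R/J_j$ is finite-dimensional. It is the sum of a part on which $x^\rho$ is invertible and a part supported at the origin. By (6), the first parts contribute $H_*(\Omega K)$.

*Step 4: the part at the origin.* This part is $R/(J_j+\mathfrak n_m)$ for large $m$, where $\mathfrak n_m$ is spanned by the $x^\lambda$ with $(\rho,\lambda)\ge m$.

By Lemma 7.1, the open set $\operatorname{Gr}^e\smallsetminus Y_m$ is paved by finitely many cells. Its equivariant Borel–Moore homology is free over $\mathbb Q[u]$ on the classes of the closures of these cells. Restriction from $\mathsf H_*$ is therefore onto. After localization it becomes the quotient map $R\to R/\mathfrak n_m$.

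It follows that $R/(J_j+\mathfrak n_m)$ has a basis indexed by the $\lambda\in X^+$ with $d(\lambda)<j$ and $(\rho,\lambda)<m$. So each $\lambda$ contributes one class, in degree $2d(\lambda)$.

All these constructions respect the decomposition by $\pi_1(K)$. By Theorem 2, the point $z^{-\lambda}$ belongs to the class $q=[z^{\lambda+\rho}]$. ∎

**Example 7.5.** In type $A_n$, the numbers $d(\omega_i)$ are
$$1,3,\dots,2r-1\quad(n=2r),\qquad\qquad 1,3,\dots,2r-3,\ r-1\quad(n=2r-1).$$
For $n=2$, the extra classes lie in degrees $0,4,8,\dots$ when $q=-1$, and in degrees $2,6,10,\dots$ when $q=1$. For $n=3$ and $q=1$, both coordinates of $\lambda$ must be odd, which gives $t^4+2t^8+3t^{12}+\cdots$. These agree with the bouquets found in [Sa] and [AGS]. The isolated point $C_0$ accounts for the contractible component of convex curves.

For $G_2$ we have $K=SO_4$ and $d(\omega_1)=d(\omega_2)=1$. Hence $\mathcal L_G$ has three components and total Poincaré series $3/(1-t^2)^2$.

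## 8 Final Remarks

Goulart and Saldanha ask at the end of [GS1] whether the even dimensions of their spheres have a structural cause, and they suggest a symplectic one. Theorem 2 supplies a complex algebraic one: the spheres correspond to the complex cells $C_\lambda$.

Together with [SS] and [GS2], Theorem 1 gives the homotopy type of $\mathcal L_n(q)$ for every $n$ and every endpoint $q$. For other groups we have treated only closed curves. We have not computed the Betti numbers in types $B$, $C$ and $F$, where nonprincipal magical triples exist and Lemma 7.4 does not apply.

The statement of Theorem 2 makes sense for any nilpotent element of any real semisimple Lie algebra. One would compare loops whose logarithmic derivative lies in its Slodowy slice with the affine Springer fiber of its Kostant–Sekiguchi partner. Our proof uses regularity, through Lemma 2.2, and we leave this generalization as a question.
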